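# Spectral gaps of hyperbolic spin surfaces are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides which gaps can occur in the Laplacian and Dirac spectra of closed hyperbolic spin surfaces of large genus. This holds even if the Dirac gap is fixed once and for all, and the Laplacian gaps are finitely many rational intervals in $(0,1/2)$. Consequently, some true spectral exclusions have no certificate, whether from the bootstrap, the trace formula or any other fixed method of proof. We also show that there is an action of $\mathrm{SL}(2,\mathbb R)$ on a probability space, and hence a solution of the associativity constraints, whose gaps are shared by no closed surface of large genus. The proof turns the spectrum just above $1/4$ into the joint spectrum of several noncommuting operators, and then applies the theorem $\mathrm{TailoredMIP}^*=\mathrm{RE}$.

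## 1. Introduction

In this paper, we study the limits of the program of bounding hyperbolic spectra by positivity. Kravchuk, Mazáč and Pal [KMP] and Bonifacio [Bon] obtained almost sharp bounds on the first Laplace eigenvalue from the associativity of multiplication on $\Gamma\backslash\mathrm{PSL}(2,\mathbb R)$. Gesteau, Pal, Simmons-Duffin and Xu [GPSX] added spin structures and excluded combinations of Laplacian and Dirac gaps. They asked how closely solutions of the constraints correspond to actual surfaces. For $\mathrm{PSL}(2,\mathbb R)$, Adve [Adv] has since proved that every nontrivial solution with discrete spectrum comes from a compact orbifold.

One may therefore hope that every impossible pattern of gaps can be ruled out by using enough correlators. We show that this is false, and that no other method can do it either.

We use the notation of [GPSX]. Call a closed hyperbolic spin surface *gapped* if it has no harmonic spinor and $\lambda_1^{(1/2)}\ge5/4$. Equivalently, its Dirac operator has no eigenvalue in $(-1,1)$. Let $I\subset(0,1/2)$ be a finite union of open intervals with rational endpoints. A surface *avoids* $I$ if it has no Laplace eigenvalue in $I$. With an absolute constant $g_0$ fixed in Section 2, we say that

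- $I$ is *realized* if gapped surfaces of arbitrarily large genus avoid $I$;
- $I$ is *excluded* if no gapped surface of genus at least $g_0$ avoids $I$.

**Theorem 1.1 (Undecidability).** *No algorithm decides whether $I$ is realized, even under the promise that $I$ is either realized or excluded.*

**Theorem 1.2 (Incompleteness).** *Let $\mathscr F$ be a computably enumerable family of sets $I$, none of which is realized. Then some excluded set does not belong to $\mathscr F$.*

*Remark.* One can take for $\mathscr F$ the sets whose exclusion has a bootstrap certificate that is checkable in rational arithmetic, with any number of correlators. One can also take the sets whose exclusion is provable in any sound, computably axiomatized theory.

**Theorem 1.3 (A solution without a surface).** *There are an excluded set $I$ and a measure preserving action of $\mathrm{SL}(2,\mathbb R)$ on a probability space $\Omega$ with the following properties. Almost every orbit is the spin bundle of a complete hyperbolic surface of infinite area. The Laplacian on the weight zero vectors of $L^2(\Omega)$ has no spectrum in $I$. The Dirac operator on the vectors of weight $\pm1/2$ has no spectrum in $(-1,1)$.*

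*Remark.* Bounded smooth functions on $\Omega$ multiply associatively and equivariantly. So the constraints of the bootstrap hold on $\Omega$, with spectral sums replaced by integrals.

The idea is as follows. A Dirac gap and a Laplacian gap $(\varepsilon,1/4)$ together force a surface to consist of bounded pieces joined by long collars. A collar of half-length $L$ resonates at the eigenvalue $1/4+t^2$ when $tL$ is close to $\pi\mathbb Z$. If the lengths are rationally independent, varying $t$ detunes the different types of collar independently. The Laplace spectrum then records the spectra of all the operators $H+\sum y_cP_c$, where $H$ describes tunnelling between collars and $P_c$ projects onto the collars of type $c$. Such data can enforce the relations of a finitely presented algebra. The main difficulty is to recover this structure from an *arbitrary* surface with the given gaps.

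We now place these results among earlier work. Kollár and Sarnak [KS] studied gap sets of cubic graphs and raised the corresponding question for hyperbolic surfaces. For a single Laplacian gap above zero, the large genus threshold is $1/4$ [HM]. Bounds from the trace formula appear in [FP]. Surfaces of unbounded genus with a uniform Dirac gap were first constructed by Adve and Giri [AG]. Undecidability of spectral gaps is known for quantum spin systems [CPW], where the input specifies the interaction. Here the local geometry is fixed, and the input is only a list of intervals.

Our source of undecidability is the theorem of Bowen, Chapman and Vidick [BCV], which strengthens $\mathrm{MIP}^*=\mathrm{RE}$ [JNVWY]. The deduction of Theorem 1.3 follows the logic of the disproof of the Aldous–Lyons conjecture [BCLV]. Describing thin networks and pinched surfaces by scattering matrices is an established technique; see [Gri, Sch].

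### 1.1. Organization of the paper

Section 2 treats the geometry of pinched surfaces. Section 3 shows how spectra enforce algebraic relations. In Section 4 we pass from solutions of the relations to surfaces, and in Section 5 from surfaces back to solutions. Section 6 proves the theorems, and Section 7 lists open questions. Appendix A puts the result of [BCV] into the form we need.

**Technical note.** Surfaces are connected and oriented, and $\Delta\ge0$. A *matrix ultraproduct* is a tracial ultraproduct of matrix algebras. Its trace is faithful, and each of its nonzero corners is again a matrix ultraproduct.

## 2. Spectral geometry on a pinched spin-surface

Closed geodesics of length $\ell<1/10$ are simple and disjoint. Around each one the metric is $d\rho^2+\ell^2\cosh^2\!\rho\,d\vartheta^2$, with $\vartheta\in\mathbb R/\mathbb Z$. Its *collar* is the region $|\rho|\le L$, where $\ell\cosh L=1$. Collars remain embedded and disjoint when extended to boundary length $2$ [Bus].

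### 2.1. Decomposition into bounded pieces

Let $X$ be gapped and avoid $(\varepsilon,1/4)$. Remove all closed geodesics shorter than $\varepsilon^{0.9}$. The closures in $X$ of the remaining components are the *pieces* of $X$.

**Proposition 2.1.** *There are absolute constants $\varepsilon_0,A_0$ such that every piece has area at most $A_0$ when $\varepsilon\le\varepsilon_0$.*

We fix $g_0$ with $4\pi(g_0-1)>A_0$. In genus at least $g_0$, every piece then has nonempty boundary. The proof uses the following lemma; compare the results on confined subgroups in [GL, CGYZ].

**Lemma 2.2.** *A complete noncompact hyperbolic surface $Y$ with injectivity radius bounded above has spectrum below $1/4$.*

*Proof.* Suppose $\Delta\ge1/4$ on $Y$. This inequality and the upper bound on the injectivity radius pass to pointed limits. The latter bound rules out trivial and cyclic fundamental groups.

If the injectivity radius has infimum zero, then $Y$ or one of its pointed limits has a cusp. A nonelementary Fuchsian group with a parabolic element has critical exponent greater than $1/2$ [Bea]. Its quotient therefore has spectrum below $1/4$ [Sul], a contradiction.

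Otherwise, choose $u>0$ with $\Delta u=u/4$ [Sul]. Its lift to $\mathbb H$ is an integral of square roots of Poisson kernels against a positive measure. So $|\nabla\log u|\le1/2$, with equality at a point only if the measure is a point mass. The mean of the lift over a circle of radius $r$ about a fixed point is $O(re^{-r/2})$. Hence $\sup|\nabla\log u|=1/2$. Take a pointed limit along points approaching this supremum. After normalization, $u$ converges to $(\operatorname{Im}z)^{1/2}$. A discrete group preserving this function is trivial or cyclic, again a contradiction. ∎

*Proof of Proposition 2.1.* Zero lies in the Dirac spectrum of $\mathbb H$, so some compactly supported spinor satisfies $\|D\psi\|<\|\psi\|$. Thus gapped surfaces have uniformly bounded injectivity radius, as observed in [AG].

Suppose that $\varepsilon_k\to0$ and that $X_k$ has a piece with area tending to infinity. Choose a base point in this piece outside all collars, and pass to a pointed limit $Y$. Compactly supported approximate eigenfunctions on $Y$ transplant to $X_k$, so $Y$ has no spectrum in $(0,1/4)$. If its area were infinite, $0$ could not be an isolated point of its spectrum. We would have $\Delta\ge1/4$, contrary to Lemma 2.2. So $Y$ has finite area.

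It follows that the base point lies in a subsurface $Y_k\subset X_k$ of the same area as $Y$, cut out by geodesics with lengths tending to zero. Let $\ell_k$ be the total length of those which have $Y_k$ on only one side. Smooth the indicator function of $Y_k$ as follows. In the collars of these geodesics use the harmonic function $\frac12\pm\frac1\pi\arctan\sinh\rho$, adjusted within distance $1$ of the two ends. The resulting $f$ satisfies
$$\|f\|=O(1),\qquad \|\nabla f\|^2\asymp\ell_k,\qquad \|\Delta f\|^2=O(\ell_k^2).$$
On the spectrum of $X_k$ we have $\lambda\le\varepsilon_k+4\lambda^2$. Hence $\ell_k=O(\varepsilon_k)$, which is eventually less than $\varepsilon_k^{0.9}$. The piece is then contained in the closure of $Y_k$, a contradiction. ∎

### 2.2. Scattering by a collar

Let $\lambda=1/4+t^2$, with $t$ real and nonzero. The *zero mode* of $f$ in a collar is $g(\rho)=\sqrt{\ell\cosh\rho}\int f\,d\vartheta$. If $\Delta f=\lambda f$, then
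$$-g''+\frac{g}{4\cosh^2\rho}=t^2g.\tag{2.1}$$
On each half-collar $a$, let $\rho\ge0$ be the distance to the geodesic. Define the *amplitudes* $\psi_a,\chi_a$ by
$$g(L)=\psi_a-\chi_a,\qquad g'(L)=it(\psi_a+\chi_a).$$

Let $\sigma$ exchange the two halves of the collar. The amplitudes of solutions of (2.1) are those with $\psi=T(t)\chi$, for a unitary matrix $T(t)$. The scattering coefficients of this potential on the whole line are classical [LL, §25]. They give
$$T(t)=e^{2itL}N(t)+O(\ell^2/|t|),\qquad N(t)=\frac{t\,\Gamma(\frac12-it)^2}{\sinh(\pi t)\,\Gamma(1-it)^2}\bigl(1+i\sinh(\pi t)\,\sigma\bigr).\tag{2.2}$$
In particular, with $h=\pi/2$,
$$N(t)=1+2it(2\log2+h\sigma)+O(t^2).\tag{2.3}$$

### 2.3. Scattering by a piece

Let $V$ be a piece. As its *ports* we take its boundary half-collars, together with both halves of some chosen interior collars. The rest of $V$ is its *core*. Each port meets the core in an *interface* circle of length $1$.

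We remove the zero modes in the ports, as in the theory of pseudo-Laplacians [CdV]. Let $\mathcal F_V$ consist of the functions that

- are $H^1$ on the core and on the union of the ports,
- have mean zero on every circle in a port, and
- have a constant jump across each interface.

Let $\mathfrak q$ be the Dirichlet form on $\mathcal F_V$, with eigenvalues $\nu_j$ and orthonormal eigenfunctions $F_j$. Let $\beta_a(F)$ be the mean of $F$ on the interface of $a$, taken from the core side. These functionals are uniformly bounded in the form norm. For $v\in\mathbb C^{\text{ports}}$, the solution of
$$(\mathfrak q-\lambda)(F,G)=\sum_a v_a\overline{\beta_a(G)}\qquad(G\in\mathcal F_V)\tag{2.4}$$
satisfies $\beta(F)=R(\lambda)v$, where
$$R(\lambda)=\sum_j\frac{\beta(F_j)\beta(F_j)^*}{\nu_j-\lambda},\qquad\sum_j\frac{|\beta(F_j)|^2}{\nu_j+1}=O(1).\tag{2.5}$$
This is a Neumann-to-Dirichlet matrix; compare [LS]. By Green's formula, $F$ combines with zero modes satisfying (2.1) to a solution of $\Delta f=\lambda f$ precisely when
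$$g(L)=R(\lambda)v,\qquad g'(L)=\tfrac12\tanh(L)\,g(L)-v.$$

For such data $\langle g(L),g'(L)\rangle$ is real, so $|\psi|=|\chi|$. Hence $v\mapsto\psi$ is invertible, and the matching condition reads
$$\chi=S_V(t)\psi.$$
Here $S_V(t)$ is unitary and rational in $t$ and $R(1/4+t^2)$. It satisfies $S_V(-t)=S_V(t)^{-1}$.

The nonzero modes couple different pieces only weakly. A half-collar is conformal to a flat cylinder of circumference $1$ and length about $\pi/2\ell$. At flat distance $s$ from the interface, its area density is
$$\ell^2/\sin^2(\ell s+\arcsin\ell)=(1+s)^{-2}+O(\ell^2).\tag{2.6}$$
Choose $\eta(s)$ equal to $1$ on the first half of the cylinder and to $0$ near the geodesic, with $\eta'=O(\ell)$. For $F,G$ with mean zero on circles, the Poincaré inequality on circles gives
$$\|(1-\eta)F\|\le C\ell\|\nabla F\|,\qquad|\mathfrak q(\eta F,G)-\mathfrak q(F,\eta G)|\le C\ell\|\nabla F\|\|\nabla G\|.\tag{2.7}$$

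### 2.4. The thrice-punctured sphere

The same definitions apply to $V_0=\Gamma(2)\backslash\mathbb H$, with the three cusps as ports. Its form $\mathfrak q$ has discrete spectrum [CdV]. Fix a rational $t_0\in(0,1/4)$ such that it has no eigenvalue in $(1/4,1/4+2t_0^2]$.

Comparison with the constant terms of Eisenstein series gives $S_0(t)=-\Phi(\frac12-it)$, where [Hux]
$$\Phi(s)=\frac{\zeta^*(2s-1)}{\zeta^*(2s)}\cdot\frac{2+(2^{2s}-2)\Theta}{2^{2s}(2^{2s}-1)}.$$
Here $\zeta^*$ is the completed zeta function, and $\Theta$ is the $3\times3$ matrix with diagonal entries $0$ and other entries $1$. Thus
$$S_0(t)=1+2it(w_0+w\Theta)+O(t^2),\qquad w=-\log2,\quad w_0\in\mathbb R.\tag{2.8}$$

**Lemma 2.3.** *The core of a pair of pants with boundary lengths at most $\ell$ is $(1+O(\ell))$-bi-Lipschitz to the core of $V_0$, by a map that is isometric on the interfaces.*

*Proof.* Cut along the seams, and place one hexagon in the hyperboloid model. The unit normals $e_i$ to the seams satisfy $\langle e_i,e_j\rangle=-\cosh(\ell_k/2)$. This Gram matrix remains nondegenerate when the lengths vanish, so the $e_i$ can be chosen smoothly in the lengths. The interface arcs have length $1/2$ and equations
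$$|\langle z,e_i\times e_j\rangle|=\ell_k^{-1}\sinh(\ell_k/2)\sqrt{1-\ell_k^2}.$$
These are also smooth at $\ell_k=0$. The truncated hexagons therefore form a smooth family of compact domains with corners. ∎

## 3. Algebraic relations from spectra

### 3.1. Rule systems

**Definition 3.1.** A *rule system* consists of a finite connected simple $4$-regular graph $Z$, disjoint finite sets $\mathcal C_i$ indexed by its vertices, and finitely many rules of two kinds.

- An *edge rule* is an edge $ij$ with subsets $\alpha\subset\mathcal C_i$ and $\alpha'\subset\mathcal C_j$.
- A *cycle rule* is an induced cycle $i_1,\dots,i_k$ with subsets $\alpha_r\subset\mathcal C_{i_r}$, such that each cyclically consecutive pair is an edge rule.

A *model* in a nonzero unital $C^*$-algebra consists of unitaries $u_{ij}=u_{ji}^*$ on the edges and projections $q_c$, with $\sum_{c\in\mathcal C_i}q_c=1$ for each $i$. Writing $q_\alpha=\sum_{c\in\alpha}q_c$, we require for the two kinds of rule that
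$$q_\alpha u_{ij}=u_{ij}q_{\alpha'},\qquad u_{i_1i_2}\cdots u_{i_ki_1}\,q_{\alpha_1}=q_{\alpha_1}.$$

A model is *measured* if it is given by measure preserving bijections and subsets of a probability space. It is *finite* if that space is a finite set with uniform measure. Such a model defines a covering graph of $Z$, whose vertices over $i$ are coloured by $\mathcal C_i$.

**Proposition 3.2.** *From a Turing machine $M$ one can compute a rule system with the following properties.*

1. *If $M$ halts, there are finite models whose covering graphs are connected and arbitrarily large.*
2. *If there is a model in a matrix ultraproduct, then $M$ halts.*

This is a reformulation of [BCV], proved in Appendix A.

### 3.2. The tunnelling operator

Fix a rule system, and let $\mathcal A$ be the universal $C^*$-algebra of its relations. Split each vertex $i$ of $Z$ into two vertices, each keeping two of the old edges. Join them by a new edge, the *site* $i$. The old edges are called *bridges*. This gives a simple cubic graph $Z^\circ$. The set $\mathcal C$ of *colours* is the disjoint union of the $\mathcal C_i$ and the set of bridges.

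We define matrices over $\mathcal A$, indexed by the half-edges of $Z^\circ$.

- $\sigma$ exchanges the halves of each edge, with entry $1$ on a site and $u_{ij}$ on a bridge.
- $\Theta$ has entry $1$ between distinct half-edges at the same vertex.
- $P_c$ is diagonal. For $c\in\mathcal C_i$ it is $q_c$ on the two halves of the site $i$. For a bridge $c$ it is $1$ on the two halves of $c$. Its other entries vanish.

For $y\in\mathbb R^{\mathcal C}$ we also write $y$ for $\sum y_cP_c$. Put
$$H=\kappa+h\sigma+w\Theta,\qquad\kappa=2\log2+w_0.$$

**Proposition 3.3.** *Let $H'$ be a self-adjoint element of a nonzero unital $C^*$-algebra, and let $P'_c$ be projections with sum $1$. Suppose that*
$$\operatorname{spec}\Bigl(H'+\sum y_cP'_c\Bigr)\subset\operatorname{spec}(H+y)\qquad\text{for all }y\in\mathbb R^{\mathcal C}.\tag{3.1}$$
*Then the rule system has a model in a nonzero corner of that algebra.*

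*Proof.* We may take $\kappa=0$. Send $y_c\to\infty$ outside a set of colours and take Schur complements. This shows that (3.1) also holds for the compressions to that set.

*Step 1: some site colour occurs.* Suppose instead that $P'_c=0$ for all site colours, and choose a bridge $e$ with $P'_e\ne0$. The compression of $H'$ to $e$ has a spectral value $\mu\in\{\pm h\}$. Now compress to $e$ and all the colours of an adjacent site. Take $y_e=-\mu$, and $y_c=1$ on that site. The compression of $H+y$ is unitarily equivalent to a scalar $4\times4$ matrix with determinant
$$(y_e^2-h^2)(1-h^2)-w^2y_e=w^2\mu\ne0.$$
The primed compression is singular, a contradiction.

*Step 2: eliminating the bridges.* Let $H_1$, $H_0$ and $B$ be the site, bridge and off-diagonal blocks of $H$. Give all bridges the value $y=1/s$, with $s$ small. The Schur complement is
$$G(s)=H_1-B^*(s^{-1}+H_0)^{-1}B=h\sigma-2w^2s+w^2s^2(2w+hA^\circ)+O(s^3).$$
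Here $A^\circ$ joins two site half-edges, with entry $u_{ij}$, when a bridge joins their vertices. Define $G'(s)$ from $H'$ in the same way. Then $\operatorname{spec}(G'(s)+y)\subset\operatorname{spec}(G(s)+y)$ for all $y$ supported on site colours.

By Step 1, $H_1'$ has a nonzero spectral projection $\Pi$ at some $\mu\in\{\pm h\}$. Put $q'_c=\Pi P'_c\Pi$ and take $y=s^2\xi$. By perturbation theory for an isolated spectral value [Kat], the spectrum of $G'(s)+y$ near $\mu$ is that of a self-adjoint element
$$\mu+sZ_1+s^2\Bigl(Z_2+\sum\xi_cq'_c\Bigr)+O(s^3)$$
of the corner defined by $\Pi$. Here $Z_1,Z_2$ do not depend on $\xi$. The corresponding unprimed expression is
$$\mu-2w^2s+s^2\bigl(2w^3+\tfrac12hw^2A+\xi\bigr)+O(s^3).$$
The matrix $A$ is indexed by the vertices of $Z$. It has entries $\epsilon_{ij}u_{ij}$ on edges, for fixed signs $\epsilon_{ij}=\epsilon_{ji}$.

Let $s\to0$. The first order gives $Z_1=-2w^2$. After an affine change of $Z_2$, the second order gives a self-adjoint $A'$ with
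$$\operatorname{spec}\Bigl(A'+\sum\xi_cq'_c\Bigr)\subset\operatorname{spec}(A+\xi)\qquad\text{for all }\xi.$$
Scaling $\xi$ to infinity shows that each $q'_c$ is a projection. Their sum is $\Pi$. As before, the inclusion passes to compressions.

*Step 3: reading off the relations.* Let $q'_i=q'_{\mathcal C_i}$. Compressing to one vertex, or to two nonadjacent vertices, shows that the corresponding blocks of $A'$ vanish.

On two adjacent vertices the compression of $A$ squares to the identity, so that of $A'$ does too. Hence $u'_{ij}=\epsilon_{ij}q'_iA'q'_j$ is a partial isometry from $q'_j$ onto $q'_i$. For an edge rule, the same argument on $\alpha\cup\alpha'$ shows that $u'_{ij}$ carries $q'_{\alpha'}$ onto $q'_\alpha$.

For a cycle rule, compress to $\bigcup\alpha_r$. We obtain $W+W^*$ and $W'+W'^*$, where $W,W'$ are unitary shifts around the cycle. We have $W^k=\epsilon$, the product of the signs. Applying a Chebyshev polynomial gives $W'^k+W'^{-k}=2\epsilon$, so $W'^k=\epsilon$. This is the cycle relation for $u'$.

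The $q'_i$ are equivalent and have nonzero sum. Identifying them along a spanning tree of $Z$ gives the model. ∎

## 4. Surfaces from models

### 4.1. Choice of the intervals

Assign to the colours the numbers $\theta_c=2^{j/(2|\mathcal C|)}$, for $0\le j<|\mathcal C|$. They lie in $[1,\sqrt2)$ and are linearly independent over $\mathbb Q$. Substitute the matrices $\sigma,\Theta$ of Section 3.2 into $N$ and $S_0$. For $\varphi\in(\mathbb R/\pi\mathbb Z)^{\mathcal C}$ put
$$\mathcal D_0(t,\varphi)=e^{-2i\varphi}N(t)^{-1}-S_0(t).$$
By (2.3) and (2.8),
$$\mathcal D_0(t,\varphi)=e^{-2i\varphi}-1+O(t),\qquad\mathcal D_0(t,ty)=-2it(H+y)+O_y(t^2).\tag{4.1}$$

Let $\mathcal O$ be the open set of $(t,\varphi)$, with $0<t<t_0$, at which $\mathcal D_0$ is invertible. Since $\mathcal D_0$ is a difference of unitaries, this means $\|1-\mathcal D_0^*\mathcal D_0/4\|<1$. Norms of polynomial matrices over $\mathcal A$ can be computably approximated from above. Indeed, every strict upper bound has a sum of squares certificate modulo the relations, and one can search for rational approximations to it [HMc, FNT].

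We can therefore compute increasing finite unions of closed boxes $\mathcal O_n\subset\mathcal O$ such that

- $t\ge1/n$ and $\|\mathcal D_0^{-1}\|\le n$ on $\mathcal O_n$;
- every compact subset of $\mathcal O$ lies in $\mathcal O_n$ for large $n$.

Using a fine grid, compute a finite union $J_n$ of rational open intervals with two properties. It contains every $1/4+t^2$ with $(t,tn\theta)\in\mathcal O_n$. It contains only numbers $1/4+t^2$ with $(t,tn\theta)$ within $e^{-n}$ of $\mathcal O_n$. Set
$$\varepsilon_n=(2/5)^n,\qquad I_n=(\varepsilon_n,1/4)\cup J_n.$$

### 4.2. The construction

A finite model gives a covering of $Z^\circ$ with coloured edges. Place a pair of pants at each vertex. Glue with zero twists, giving an edge of colour $c$ the geodesic length $1/\cosh(n\theta_c)$. Give each pair of pants the spin structure induced from the sphere, and glue these structures.

A measured model gives, in the same way, a space of finite measure laminated by such surfaces. In that case the operators below act along the leaves, and sums over pants are integrals.

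**Proposition 4.1.** *There is an absolute $n_0$ such that the following holds for $n\ge n_0$. The resulting surface or laminated space has no Dirac spectrum in $(-1,1)$ and no Laplace spectrum in $I_n$.*

*Proof.* *The Dirac gap.* Choose functions $\eta_V$ with $\sum_V\eta_V^2=1$, each supported on a pair of pants $V$ and its three collars, with gradients $O(1/n)$. The support of $\eta_V$ embeds, with its metric and spin structure, in a Riemannian sphere of area less than $3\pi$. On a sphere every Dirac eigenvalue $\mu$ satisfies $\mu^2\ge4\pi/\mathrm{area}$ [Bär]. Therefore
$$\|D\psi\|^2=\sum_V\|D(\eta_V\psi)\|^2-\sum_V\bigl\||\nabla\eta_V|\psi\bigr\|^2\ge\bigl(\tfrac43-O(n^{-2})\bigr)\|\psi\|^2.$$

*The interval $(\varepsilon_n,1/4)$.* On each $V$ take the function that is $1$ on the core, $0$ on the boundary and harmonic in between. Its Rayleigh quotient is $O(e^{-n})<\varepsilon_n$. The double of $V$ has genus $2$, so it has at most two eigenvalues in $[0,1/4]$ [OR]. One belongs to the constants. The other has an odd eigenfunction, as our test function shows. Hence functions of mean zero on $V$ have Rayleigh quotient at least $1/4$.

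Write $f=b+u$, where $b$ is a combination of the test functions and $u$ has mean zero on every $V$. For $\lambda\in(\varepsilon_n,1/4)$,
$$\operatorname{Re}\langle(\Delta-\lambda)f,u-b\rangle\ge(\tfrac14-\lambda)\|u\|^2+(\lambda-\varepsilon_n)\|b\|^2.$$
So $\lambda$ is not in the spectrum.

*The set $J_n$.* Suppose that $\lambda=1/4+t^2\in J_n$, and that $f$ is a unit vector with $\|(\Delta-\lambda)f\|\le e^{-n}$. Call an error *negligible* if its square-summed norm over all pants is $O(n^Ce^{-n})$, with absolute constants.

The potential in (2.1) has finite first moment, so propagation across a collar costs at most a power of $n$. By (2.2), the amplitudes of $f$ satisfy $\psi=e^{2itn\theta}N(t)\chi$ up to a negligible error.

On each $V$, subtract the zero modes of $f$ in the ports and apply the cutoff $\eta$ of (2.7). Transplant the result to $V_0$, using Lemma 2.3 on the core and flat coordinates on the ports. By (2.6) and (2.7), the resulting $F$ solves (2.4) on $V_0$ up to a negligible error in the dual form norm. Here $v$ is determined by the amplitudes of $f$. By the choice of $t_0$, the resolvent of $\mathfrak q$ at $\lambda$ is $O(n^2)$. Hence $\chi=S_0(t)\psi$ up to a negligible error.

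Thus $\mathcal D_0(t,tn\theta)\psi$ is negligible. This operator has an inverse of norm at most $2n$, so $\psi$, $\chi$ and $v$ are negligible. By (2.1) the zero modes of $f$ are negligible. By (2.4) and (2.7), so is the rest of $f$. This contradicts $\|f\|=1$ for large $n$. ∎

## 5. Models from surfaces

**Proposition 5.1.** *Suppose that, for infinitely many $n$, some gapped surface $X_n$ of genus at least $g_0$ avoids $I_n$. Then the rule system has a model in a matrix ultraproduct.*

The pieces of $X_n$ need not be pairs of pants, and its collars need not have the intended lengths. We will nevertheless construct operators satisfying (3.1).

### 5.1. Step 1: Passing to a limit

Form the graph whose vertices are the pieces of $X_n$ and whose edges are their boundary geodesics. By Proposition 2.1, each piece contains a bounded number of half-collars. Choose any roots. Pass to a subsequence along which the rooted graphs converge, and along which every half-length $L_{a,n}$ converges in $(0,\infty]$. Take as ports the half-collars with $L_{a,n}\to\infty$.

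Put $L_{c,n}=n\theta_c$ for colours $c$. We may assume that every finite integer combination of the $L_{a,n}$ and $L_{c,n}$ converges in $[-\infty,\infty]$. We may also assume that
$$p_a=\lim L_{a,n}/n$$
exists. Set $p_c=\theta_c$.

Each $p_a$ is finite. Indeed, by (4.1) and Kronecker's theorem, $J_n$ contains an interval of length at least a constant times $1/n$. On the other hand, a smoothly truncated wave $e^{it\rho}$ in the port $a$ is an approximate eigenfunction with relative error $O(1/L_{a,n})$.

Call a port *long* if $p_a>0$, and *short* otherwise. Boundary ports satisfy
$$p_a\ge0.9\log(5/2)>\sqrt2/2.\tag{5.1}$$
So the two halves of a short collar lie in the same piece.

At a fixed vertex $V$ of the limit graph, the cores have uniformly bounded geometry. On the ports, functions with mean zero on circles have Rayleigh quotient at least $4\pi^2$. Hence the number of $\nu_j\le1$ is bounded. By (2.5), along a further subsequence $R(\lambda)$ converges to a meromorphic function on $\operatorname{Re}\lambda<1$, locally uniformly away from a finite set.

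The limit $S_V(t)$ is meromorphic near $0$ and unitary for real $t$. It is therefore holomorphic at $0$, and $S_V(0)$ is a self-adjoint involution. Put
$$S=\bigoplus_VS_V,\qquad K_V=\ker(1-S_V(0)).$$
Let $K_V^s\subset K_V$ consist of the vectors supported on short ports.

Now fix a finite set $U$ of vertices. Let $K$ and $K^s$ be the sums of these spaces over $U$. Let $\mathcal P$ consist of the ports at $U$ and their opposite halves. View $L_n$ as a vector in $\mathbb R^{\mathcal P\sqcup\mathcal C}$. Define $E$ to be the subspace orthogonal to all integer vectors $k$ for which $k\cdot L_n$ is bounded. It has the following properties.

- **(E1)** $p\in E$, and $E$ projects onto $\mathbb R^{\mathcal C}$. There is a vector $x$, with zero colour coordinates, such that $\operatorname{dist}(L_n-x,E)\to0$.
- **(E2)** Some $y^0\in E$ has zero colour coordinates and is positive on all short ports.
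- **(E3)** For $t>0$ and $\varphi\in tx+E$, there are $t_n\to t$ with $t_nL_n\to\varphi$ modulo $\pi$.

To check these, note that $E$ is rational. So its projection to a set of coordinates is cut out by the vectors $k$ supported on that set. If $k$ is supported on colours and short ports and $k\cdot L_n$ is bounded, then $\sum k_c\theta_c=0$, so every $k_c$ vanishes. Also $L_n$ converges modulo $E$, and its coordinates tend to $+\infty$. These facts give (E1) and (E2).

For (E3), write $L_n=x+e_n+o(1)$ with $e_n\in E$. We have $|k\cdot e_n|\to\infty$ for integer $k\notin E^\perp$. By Weyl's criterion, as $t'$ ranges over any fixed interval, $t'e_n$ equidistributes in the image of $E$ modulo $\pi$. A diagonal argument finishes the proof.

### 5.2. Step 2: Approximate eigenfunctions

For vectors $\psi$ supported on the ports at $U$, define
$$\mathcal D(t,\varphi)\psi=\bigl(e^{-2i\varphi}N(t)^{-1}-S(t)\bigr)\psi.$$
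Here $\varphi$ acts by its port coordinates, whereas in $\mathcal D_0$ it acts by its colour coordinates. Write
$$\|\psi\|_p^2=\sum_ap_a|\psi_a|^2,\qquad\|m\|_{1/p}^2=\sum_{a\text{ long}}|m_a|^2/p_a.$$

**Lemma 5.2.** *Let $t>0$ be small, let $\varphi\in tx+E$, and suppose $\|\mathcal D_0(t,\varphi)^{-1}\|\le1/\delta$. Suppose that the compression of $\mathcal D=\mathcal D(t,\varphi)$ to the short ports is invertible. If $\mathcal D\psi$ vanishes on the short ports, then*
$$\delta\|\psi\|_p\le C\|\mathcal D\psi\|_{1/p},$$
*with $C$ absolute.*

*Proof.* Choose $t_n$ by (E3), and put $\lambda_n=1/4+t_n^2$. Changing each phase by at most $\delta/4$ keeps $\mathcal D_0$ invertible. So for large $n$, the set $J_n$ contains $1/4+t'^2$ whenever $|t'-t_n|\le\delta/8n$. Therefore
$$\operatorname{dist}(\lambda_n,\operatorname{spec}X_n)\ge t\delta/5n.\tag{5.2}$$

The exact matrices $T_n^{-1}-S_n$ of $X_n$ at $t_n$ converge to $\mathcal D$. By the invertibility assumption, there are $\psi_n\to\psi$ such that $m_n=(T_n^{-1}-S_n)\psi_n$ vanishes exactly on the short ports.

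In each piece of $U$, take the solution of (2.4) with amplitudes $(\psi_n,S_n\psi_n)$, and cut it off near the boundary as in (2.7). In each collar belonging to $\mathcal P$, take the solution of (2.1) with amplitudes $(\psi_n,T_n^{-1}\psi_n)$. These fail to match only at long ports. At such a port $a$, subtract the solution with amplitudes $(0,m_{n,a})$, multiplied by a cutoff rising from $0$ to $1$ across $[L_{a,n}/2,L_{a,n}]$.

We obtain a function $f$ on $X_n$. The intervals $[L_{a,n}/4,L_{a,n}/2]$ give
$$\|f\|^2\ge\tfrac n4\bigl(\|\psi\|_p^2-o(1)\bigr).$$
Moreover $(\Delta-\lambda_n)f=r_1+r_2$. The term $r_1$ comes from the cutoffs of the zero modes and satisfies
$$\|r_1\|^2\le Ct^2n^{-1}\bigl(\|\mathcal D\psi\|_{1/p}^2+o(1)\bigr).$$
The term $r_2$ is exponentially small in $H^{-1}$, by (2.7) and (5.1). Now apply (5.2) and let $n\to\infty$. ∎

We next let $t\to0$. For $y\in E$ put
$$Q(y)=x+y+2\log2+h\sigma+S'(0)/2i.$$
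Its compression to $K$ is Hermitian, because $S$ is unitary. We have
$$\mathcal D(t,t(x+y))=1-S(0)-2itQ(y)+O(t^2).\tag{5.3}$$

Call $y$ *regular* if the compression of $Q(y)$ to $K^s$ is invertible. Fix a regular $y$ and a real $s$, and take $\varphi=sp+t(x+y)$. The short block of $\mathcal D$ does not depend on $s$. At $t=0$ it is nonnegative, with kernel $K^s$.

Block inversion in (5.3) shows that the short block is invertible for small $t>0$. Its inverse sends a vector $r$ to a vector of size $O(|r|/t)$ in $K^s$, plus a vector of size $O(|r|)$. On $K^s$ the full operator $\mathcal D$ is $O(t)$. So we can cancel the short part $r$ of $\mathcal D\psi$ by changing $\psi$ only on short ports, and this changes $\mathcal D\psi$ by $O(|r|)$. Thus Lemma 5.2 extends to every $\psi$ supported at $U$:
$$\delta\|\psi\|_p\le C\|\mathcal D\psi\|_{1/p}+O\bigl(|(\mathcal D\psi)_{\rm short}|\bigr).\tag{5.4}$$
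The last constant is independent of $t$.

Call a vertex of $U$ *interior* if all its neighbours lie in $U$.

**Lemma 5.3.** *Let $y\in E$ be regular, with $\|(H+y)^{-1}\|\le1/\delta$. Let $f\in K$ be supported at interior vertices, up to adding a vector of $K^s$. If $Q(y)f\perp K^s$, then*
$$\delta\|f\|_p\le C\sup\bigl\{|\langle Q(y)f,f'\rangle|:f'\in K,\ \|f'\|_p\le1\bigr\}.$$

*Proof.* By duality there is a vector $m$ on the long ports at $U$ such that $Q(y)f-m\perp K$ and $\|m\|_{1/p}$ equals the supremum. Put $\psi=f+it(Q(y)f-m)$. Since $1-S(0)=2$ on $K^\perp$, equation (5.3) gives $\mathcal D\psi=-2itm+O(t^2)$. Apply (5.4) and (4.1), divide by $t$, and let $t\to0$. ∎

### 5.3. Step 3: Recovering the colours

Regard $y\in E$ as the Hermitian form $\sum_ay_a|f_a|^2$ on $K_V$.

**Lemma 5.4.** *At an interior vertex $V$ there are a decomposition $K_V=K_V^s\oplus K'_V$, an inner product $\langle\cdot,\cdot\rangle'$ on $K'_V$, and orthogonal projections $P'_c$ on $K'_V$ with sum $1$, such that the following hold.*

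1. *$K'_V$ is the radical of the form $y^0$.*
2. *For $y\in E$ and $f\in K'_V$, we have $\sum_ay_a|f_a|^2=\sum_cy_c\langle P'_cf,f\rangle'$.*
3. *$K'_V\ne0$.*

*These objects do not depend on $U$ or $y^0$.*

*Proof.* Let $y\in E$ be positive on short ports, with every $y_c\ne0$. We claim that its form on $K_V$ is nondegenerate. Let $f$ lie in its radical. For large $\Lambda$, the vector $\Lambda y$ is regular. There is $f_\Lambda\in f+K^s$ with $f_\Lambda-f=O(1/\Lambda)$ and $Q(\Lambda y)f_\Lambda\perp K^s$. In Lemma 5.3 the right side stays bounded, while we may take $\delta=\Lambda\min|y_c|-\|H\|$. Hence $\|f\|_p=0$, that is, $f\in K_V^s$. The form is positive definite there, so $f=0$.

For any $y\in E$ positive on short ports, take the Schur complement of its form with respect to $K_V^s$. Regard it as a self-adjoint operator $B(y)$ on $K_V/K_V^s$, with the norm $\|\cdot\|_p$. We have $B(y-sp)=B(y)-s$. The claim therefore gives
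$$\operatorname{spec}B(y)\subset\{y_c/\theta_c:c\in\mathcal C\}.\tag{5.5}$$
In particular $B(y^0)=0$. So the form $y^0$ is nonnegative, and its radical $K'_V$ is a complement to $K_V^s$.

For arbitrary $y\in E$, let $B'(y)$ represent the restriction of its form to $K'_V$, with respect to $\|\cdot\|_p$. It is linear in $y$. It is also the limit of $B(y+\Lambda y^0)$, so it satisfies (5.5). Hence it vanishes when all $y_c$ vanish, and we can write
$$B'(y)=\sum_c(y_c/\theta_c)P'_c.$$
By (5.5) each $P'_c$ is a projection. Their sum is $B'(p)=1$. Setting $\langle f,f\rangle'=\sum_c\theta_c^{-1}\|P'_cf\|_p^2$ gives (2).

The projection of $E$ to the colours and the ports of $V$ does not depend on $U$. Any other choice of $y^0$ gives a nonnegative form, which vanishes on $K'_V$ by (2). It therefore has the same radical. This proves independence.

Finally, suppose $K'_V=0$. Let $e_a$ be the basis vector of a boundary port of $V$. It is orthogonal to $K_V=K_V^s$, so $S(0)e_a=-e_a$. Apply (5.4) to $\psi=e_a$, with $s=\pi/(2p_a)$ and any regular $y$. Then $\mathcal De_a=O(t)$. By (5.1), every $s\theta_c$ lies in $(0,\pi)$. So by (4.1), $\delta$ can be taken independent of $t$. Letting $t\to0$ gives a contradiction. ∎

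Let $\mathcal K=\bigoplus_VK'_V$, where the sum is over the whole limit graph. Its norm is equivalent to $\|\cdot\|_p$, with absolute constants. On finitely supported vectors define $H'$ by
$$\langle H'f,f'\rangle'=\langle Q(0)f,f'\rangle.$$
By Lemma 5.4(2), this does not depend on the choice of $x$.

**Lemma 5.5.** *The operator $H'$ is bounded, and $(H',P'_c)$ satisfies (3.1).*

*Proof.* Let $y\in\mathbb R^{\mathcal C}$ satisfy $\|(H+y)^{-1}\|\le1/\delta$. Let $f\in\mathcal K$ be finitely supported. Choose $U$ so large that the support of $f$ and its neighbours are interior, and extend $y$ to a vector of $E$.

Since $y^0f\perp K$, there is $f_\Lambda\in f+K^s$ with $f_\Lambda-f=O(1/\Lambda)$ and $Q(y+\Lambda y^0)f_\Lambda\perp K^s$. It is supported at the same vertices as $f$, because short collars lie within pieces. Apply Lemma 5.3. The supremum may be taken over vectors in the spaces $K'_V$, which lie in the radical of $y^0$. Letting $\Lambda\to\infty$ gives
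$$\delta\|f\|'\le C\Bigl\|\Bigl(H'+\sum y_cP'_c\Bigr)f\Bigr\|'.$$

The entries of $H'$ between different vertices come from $h\sigma$ on boundary ports. By (5.1) they form a bounded operator. The rest of $H'$ is block diagonal, so $H'$ is essentially self-adjoint. The inequality thus shows that $H'+\sum y_cP'_c$ is invertible whenever $H+y$ is. Adding a constant to all the $y_c$ gives (3.1), and hence boundedness. ∎

### 5.4. Step 4: Returning to finite matrices

*Proof of Proposition 5.1.* Order the half-collars in each piece of $X_n$. Label the piece with the following data:

- the pairing of its interior half-collars;
- the numbers $L_{a,n}/n$, and all integer combinations of its $L_{a,n}$ and the $n\theta_c$, as points of $[-\infty,\infty]$;
- for each possible choice of ports, the function $R$ on $\mathbb C\setminus[0,\infty)$.

Label each edge by the two half-collars that it joins. By (2.5) and Montel's theorem, the labels lie in a fixed compact metrizable space. Choose the root uniformly at random, and pass to a Benjamini–Schramm limit.

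Almost every limiting labelled graph is a pointed limit of the kind studied above. It therefore carries operators $H',P'_c$ satisfying (3.1). By construction, $K'_V$ and the blocks of these operators are Borel functions of the labels. Embed each $K'_V$ isometrically, in a Borel way, into a fixed $\mathbb C^d$. The blocks are uniformly bounded by Lemma 5.5.

Approximate these Borel functions in measure by uniformly bounded continuous functions, and evaluate the latter on the finite graphs. The degrees are bounded, so the resulting matrices are uniformly bounded. A diagonal sequence defines elements $H',P'_c$ of a matrix ultraproduct. Their $*$-moments are the expected normalized traces, at the root, of the corresponding words in the limiting operators.

Since the trace is faithful, the $P'_c$ are orthogonal projections, and $H'$ is a self-adjoint element of the corner defined by their sum. This corner is nonzero by Lemma 5.4(3). In it, the spectrum of $H'+\sum y_cP'_c$ is the support of its spectral distribution. So (3.1) holds, and Proposition 3.3 supplies the model. ∎

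## 6. Results: proofs of the theorems

For a Turing machine $M$, take the rule system of Proposition 3.2. Write $I_n(M)$ for the sets of Section 4.1, with $n\ge n_0$. They are computable from $M$ and $n$. Propositions 3.2, 4.1 and 5.1 give the following dichotomy.

- If $M$ halts, every $I_n(M)$ is realized.
- If $M$ does not halt, $I_n(M)$ is excluded for all large $n$.

*Proof of Theorem 1.2.* Suppose that $\mathscr F$ contains every excluded set. Then $M$ fails to halt if and only if some $I_n(M)$ lies in $\mathscr F$. This would computably enumerate the non-halting machines, which is impossible. ∎

*Proof of Theorem 1.1.* Given such an algorithm, let $\mathscr F$ be the family of inputs on which it answers "not realized". This family contradicts Theorem 1.2. ∎

*Proof of Theorem 1.3.* Let $F$ be the free group on the edges of $Z$. A measured model gives an $F$-invariant probability measure on $(\prod_i\mathcal C_i)^F$, by recording colours along orbits. This measure is supported on the closed set of configurations all of whose translates obey the rules. Here a cycle rule says that a certain element of $F$ fixes the configuration whenever certain colours occur. Conversely, every such measure gives a measured model.

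If there is no such measure, then by compactness the linear program for its marginal on some finite ball of $F$ is infeasible. So the machines with no measured model are computably enumerable; compare [BCLV]. None of them halts. Since the non-halting machines are not computably enumerable, some non-halting $M$ has a measured model.

Choose $n$ so that $I=I_n(M)$ is excluded. Let $\Omega$ be the space of spin frames along the leaves of the laminated space of Section 4.2. Haar measure times the transverse measure is finite and $\mathrm{SL}(2,\mathbb R)$-invariant. Proposition 4.1 gives the two gaps. A leaf of finite area would give a finite model, which Proposition 3.2(2) forbids. ∎

## 7. Discussion

Several questions remain open.

1. In Proposition 5.1, the Dirac gap is used only to bound the injectivity radius from above. So Theorems 1.1 and 1.2 also hold for the Laplacian alone, among closed surfaces with injectivity radius everywhere at most a large fixed constant. We have not proved undecidability for the Laplacian with no such restriction, nor for orbifolds.
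2. Our sets $I$ have many components. The theorems do not decide whether the bootstrap is complete for the two-parameter exclusion plots of [GPSX].
3. The constant $g_0$ comes from compactness, and the example in Theorem 1.3 comes from a computability argument. An explicit example with few intervals would be of interest.

## Appendix A. Rule systems from tailored games

In a *tailored game*, each of finitely many questions is answered by a list of bits, some of which are called readable. For each pair of questions that can be asked, the values of their readable bits select a system of equations $X_1+\dots+X_r=b$ over $\mathbb F_2$ in the answer bits. The answers are accepted if they satisfy this system.

A synchronous strategy assigns to each question a projection valued measure on a common finite-dimensional space. The probability of a pair of answers is the normalized trace of the product of their projections.

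**Theorem A.1** ([BCV, Theorem 1.1]). *From a Turing machine $M$ one can compute a tailored game with the following properties. If $M$ halts, the game has a perfect $Z$-aligned permutation strategy commuting along edges. If $M$ does not halt, every synchronous strategy wins with probability at most $1/2$.*

The strategy in the halting case consists of a finite set with a sign flip $J$, and an involution $X$ commuting with $J$ for each answer bit. These satisfy the following conditions.

- Involutions belonging to one question, or to two questions that can be asked together, commute.
- At each point, a readable $X$ acts as $J^{\gamma(X)}$ for some $\gamma(X)\in\mathbb F_2$.
- For each equation selected by these values, $J^bX_1\cdots X_r$ fixes that point.

*Proof of Proposition 3.2.* Consider self-adjoint unitaries $J,X$ and a partition of unity $q_{\gamma,\pm}$, where $\gamma$ runs over assignments to all readable bits. Write $q_\gamma$ and $q_\pm$ for the partial sums. Impose the commutation relations above, together with
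$$Jq_+=q_-J,\qquad XJ^{\gamma(X)}q_\gamma=q_\gamma,\qquad J^bX_1\cdots X_r\,q_\gamma=q_\gamma.\tag{A.1}$$
Here $X$ runs over the readable bits, and the last relation runs over the equations selected by $\gamma$. If $M$ halts, these relations have a solution by permutations and subsets of a finite set.

Suppose they have a solution in a matrix ultraproduct. The first relation shows that $J$ has trace zero, so $(1-J)/2\ne0$. Let $e\le(1-J)/2$ be a nonzero joint spectral projection for the bits of a pair of questions that can be asked. Choose $\gamma$ with $q_\gamma e\ne0$. Take adjoints of the last two relations for this pair, and multiply by $e$ on the right. We find that the readable answers on $e$ agree with $\gamma$, and that the selected equations hold. So we have a perfect strategy in a corner of the ultraproduct. Lifting its partitions of unity to matrices gives strategies whose winning probability tends to $1$. Hence $M$ halts.

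It remains to express these relations as a rule system. Let $k\ge3$ bound the lengths of all the words used. Form a multigraph on $\mathbb Z/k$, with one edge $r\to r+1$ for each generator and one labelled $1$. Add one unlabelled edge $0\to1$. Each word, padded with $1$'s, is an embedded cycle through $0$.

Require trivial holonomy for the word $1\cdots1$. Require it also for each word with one generator in exactly two positions and $1$ elsewhere. After identifying the fibres along the edges labelled $1$, these conditions say that all edges with a given label carry the same involution. Every relation above is now a condition on the holonomy of an embedded cycle.

Replace each vertex by a tree so that all degrees are at most $3$, and subdivide every edge. The cycles remain embedded and become induced. Then repeatedly take two copies of the graph and join corresponding vertices of degree less than $4$. This produces a connected simple $4$-regular graph $Z$, containing the previous graph as an induced subgraph.

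Use strings of bits as colours. At a base vertex over $0$, some of the bits encode $(\gamma,\pm)$. Edge rules can transport any projection defined by these bits along any path, if we reserve a new bit for each step. For a relation involving $q_\gamma$, transport $q_\gamma$ to the relevant cycle and around it, and impose a cycle rule. For $Jq_+=q_-J$, transport $q_+$ around the path representing $J$, and let the last edge rule identify it with $q_-$. For the unconditional relations, use cycle rules with full colour sets.

Every model of this system gives a solution of the original relations, which proves (2). Conversely, a permutation solution gives a finite model, in which the new bits are the indicator functions of the transported subsets. The unlabelled edge occurs in no rule. Take many disjoint copies of the finite model, and choose the holonomy through that edge to be a single cyclic permutation. The covering graph is then connected, which proves (1). ∎

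## References

- [Adv] A. Adve, *A converse theorem for hyperbolic surface spectra and the conformal bootstrap*, arXiv:2509.17935.
- [AG] A. Adve, V. Giri, *A spectral gap for spinors on hyperbolic surfaces*, arXiv:2506.17092.
- [Bär] C. Bär, *Lower eigenvalue estimates for Dirac operators*, Math. Ann. 293 (1992).
- [Bea] A. Beardon, *The exponent of convergence of Poincaré series*, Proc. London Math. Soc. 18 (1968).
- [Bon] J. Bonifacio, *Bootstrapping closed hyperbolic surfaces*, arXiv:2111.13215.
- [BCLV] L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, *The Aldous–Lyons conjecture I: subgroup tests*, arXiv:2408.00110.
- [BCV] L. Bowen, M. Chapman, T. Vidick, *The Aldous–Lyons conjecture II: undecidability*, arXiv:2501.00173.
- [Bus] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992.
- [CGYZ] I. Choi, I. Gekhtman, W. Yang, T. Zheng, *Confined subgroups in groups with contracting elements*, arXiv:2405.09070.
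- [CdV] Y. Colin de Verdière, *Pseudo-laplaciens II*, Ann. Inst. Fourier 33 (1983).
- [CPW] T. Cubitt, D. Pérez-García, M. Wolf, *Undecidability of the spectral gap*, Nature 528 (2015).
- [FP] M. Fortier Bourque, B. Petri, *Linear programming bounds for hyperbolic surfaces*, arXiv:2302.02540.
- [FNT] T. Fritz, T. Netzer, A. Thom, *Can you compute the operator norm?*, Proc. Amer. Math. Soc. 142 (2014).
- [GL] I. Gekhtman, A. Levit, *Stationary random subgroups in negative curvature*, arXiv:2303.04237.
- [GPSX] E. Gesteau, S. Pal, D. Simmons-Duffin, Y. Xu, *Bounds on spectral gaps of hyperbolic spin surfaces*, arXiv:2311.13330.
- [Gri] D. Grieser, *Spectra of graph neighborhoods and scattering*, arXiv:0710.3405.
- [HMc] J. W. Helton, S. McCullough, *A Positivstellensatz for non-commutative polynomials*, Trans. Amer. Math. Soc. 356 (2004).
- [HM] W. Hide, M. Magee, *Near optimal spectral gaps for hyperbolic surfaces*, Ann. of Math. 198 (2023).
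- [Hux] M. Huxley, *Scattering matrices for congruence subgroups*, in *Modular Forms (Durham, 1983)*, Horwood, 1984.
- [JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, $\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383.
- [Kat] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1976.
- [KS] A. Kollár, P. Sarnak, *Gap sets for the spectra of cubic graphs*, arXiv:2005.05379.
- [KMP] P. Kravchuk, D. Mazáč, S. Pal, *Automorphic spectra and the conformal bootstrap*, arXiv:2111.12716.
- [LL] L. Landau, E. Lifshitz, *Quantum Mechanics*, 3rd ed., Pergamon, 1977.
- [LS] M. Levitin, A. Strohmaier, *Computations of eigenvalues and resonances on perturbed hyperbolic surfaces with cusps*, arXiv:1812.05554.
- [OR] J.-P. Otal, E. Rosas, *Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$*, Duke Math. J. 150 (2009).
- [Sch] M. Schulze, *On the resolvent of the Laplacian on functions for degenerating surfaces of finite geometry*, arXiv:math/0410434.
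- [Sul] D. Sullivan, *Related aspects of positivity in Riemannian geometry*, J. Differential Geom. 25 (1987).
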